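\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\ex}[1]{\medskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\title{Talagrand's Inequality and Weak Transport Estimates for Unbiased Rounding in Matroids and General $0/1$-Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

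\begin{abstract}
We show that every point of a matroid base polytope is the mean of a random basis that satisfies {\it Talagrand's convex distance inequality}, and {\it Marton's weak transport inequality}, with an absolute constant. Convex Lipschitz functions and non-negative submodular functions, monotone or not, then have dimension-free bounds for both tails, as they do under independent rounding.

More generally, we determine up to a universal factor the best constant that unbiased rounding can achieve in an arbitrary $0/1$-polytope. It lies between $k/\log 3$ and $25k/2$, where $k$ is the largest Hamming length of an edge. The rounding is given by the {\it Wachspress coordinates} of the point. The proof combines Pr\'ekopa's theorem, Kantorovich duality, and an exact computation along coordinate lines.
\end{abstract}

\tableofcontents

\section{Introduction}

We are concerned with how much of the concentration of independent rounding survives when the rounded point must obey hard constraints. Let $V\subset\{0,1\}^n$ have at least two points and let $P=\conv V$. An {\it unbiased rounding} of $x\in P$ is a probability measure on $V$ with mean $x$. Write $\PP(A)$ for the set of probability measures on $A$. The {\it convex distance} from $s\in\{0,1\}^n$ to a non-empty set $A\subset\{0,1\}^n$ is given by
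\begin{equation}
d(s,A)^2=\min_{p\in\PP(A)}\ \sum_{j=1}^n p\{y;\ y_j\neq s_j\}^2 .
\end{equation}
It is also the Euclidean distance from $s$ to $\conv A$.

\begin{defn}
Say that $\mu\in\PP(V)$ satisfies the {\it convex distance inequality with constant $K$} if
\begin{equation}\label{tal}
\mu(A)\int e^{d(s,A)^2/K}\,d\mu(s)\leq 1\quad\hbox{for every non-empty $A\subset\{0,1\}^n$.}
\end{equation}
Let $\kappa(P)$ be the infimum of those $K$ for which every $x\in P$ has an unbiased rounding satisfying (\ref{tal}). Let $k(P)$ be the largest number of coordinates in which two adjacent vertices of $P$ differ.
\end{defn}

Talagrand's theorem \cite{Ta1} on product measures gives $\kappa([0,1]^n)\leq4$. The basic constrained case is that of a matroid polytope, where concentration was first studied in general by Chekuri, Vondr\'ak and Zenklusen \cite{CVZ1}. They proved Chernoff bounds for linear functions under swap and pipage rounding. For swap rounding, they also bounded the lower tail of a {\it monotone} submodular function relative to its multilinear extension, and noted that their argument gives no upper tail. Harvey and Olver \cite{HO} extended the lower tail bound to pipage rounding. Qiu and Singla \cite{QS} asked for dimension-free concentration of submodular functions under negative dependence, and Duppala et al.\ \cite{DLLSV} obtained it, again for the lower tail of monotone functions. A negatively associated rounding for all matroids was announced in \cite{PSV}, but its proof has a gap (see \cite{QS,DLLSV}).

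Another natural candidate is the rounding of maximal entropy. It is strongly log-concave \cite{ALOV}, so functional inequalities for the basis exchange walk apply to it \cite{CGM,Er}. That walk removes each element at rate at most one, but it can insert a given element at a rate proportional to the rank. The usual derivation of (\ref{tal}) requires both rates to be bounded. Adamczak and Polaczyk \cite{AP} obtained such bounds, for another walk, in the case of Bernoulli variables conditioned on their sum, and deduced (\ref{tal}) with $K=84$. These measures realize all interior marginals \cite{CDL}, so uniform matroids have $\kappa\leq84$. As far as we know, it has remained open whether $\kappa$ is bounded over all matroids. The following answers this question, together with its analogue for every $0/1$-polytope.

\begin{thm}\label{main}
For every $0/1$-polytope $P$ of positive dimension,
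\begin{equation}
\frac{k(P)}{\log 3}\ \leq\ \kappa(P)\ \leq\ \frac{25}{2}\,k(P).
\end{equation}
In particular, $\kappa(P)\leq 25$ for the base polytope and the independent set polytope of any matroid.
\end{thm}

From now on $k=k(P)$. The upper bound is achieved by maximizing a random linear functional whose law is adapted to $x$.

\begin{defn}\label{wach}
For $x\in P$, let $V_x$ be the vertex set of the smallest face of $P$ containing $x$, and let $E$ be the linear span of $V_x-x$. On $E$, set
\begin{equation}
\varphi(w)=\max_{v\in V_x}\ip{w}{v-x}\quad\hbox{and}\quad d\rho(w)=\frac{e^{-\varphi(w)}\,dw}{\int_E e^{-\varphi}} .
\end{equation}
Let $S(w)\in V_x$ be the maximizer, which is unique for almost every $w$. The {\it Wachspress measure} $\mu_x$ is the law of $S$ under $\rho$. If $x$ is a vertex, then $\mu_x=\delta_x$.
\end{defn}

The integral converges because $x$ is in the relative interior of its face. The normal cone at each $v\in V_x$ has non-empty interior in $E$, so $\mu_x(v)>0$. The measure itself is classical. Its weights are the Wachspress coordinates of $x$ \cite{Wa,JSWD}, and after translation it is the moment measure of $\varphi$ in the sense of Cordero-Erausquin and Klartag \cite{CK}. Section 2 contains examples, as well as the lower bound in Theorem \ref{main}. In Section 3 we describe $\rho$ along coordinate lines, which shows in particular that $\mu_x$ has mean $x$.

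Our main estimates apply to functions that satisfy a one-sided Lipschitz condition, with weights that may depend on the point.

\begin{defn}
A {\it certificate} for $f:V_x\to\R$ is a map $\alpha:V_x\to[0,\infty)^n$ such that
\begin{equation}\label{cert}
f(s)-f(v)\leq\sum_{j:\,v_j\neq s_j}\alpha_j(s)\quad\hbox{for all $s,v\in V_x$.}
\end{equation}
We then write $r_j(s)=|s_j-x_j|\in[0,1]$ and $\Gamma(s)=\sum_j r_j(s)\alpha_j(s)^2$.
\end{defn}

In Section 4 we prove the following.

\begin{thm}\label{expo}
Let $x\in P$ and let $\alpha$ be a certificate for $f:V_x\to\R$.
\begin{enumerate}
\item We have
\begin{equation}\label{U}
\int\exp\Big(f-\frac k2\,\Gamma\Big)\,d\mu_x\leq\exp\Big(\int f\,d\mu_x\Big).
\end{equation}
\item If $|f(s)-f(v)|\leq b$ whenever $s,v\in V_x$ are adjacent, then
\begin{equation}\label{L}
\log\int e^{-f}\,d\mu_x\leq-\int f\,d\mu_x+\frac k2\,e^{b}\int\Gamma\,d\mu_x .
\end{equation}
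\end{enumerate}
\end{thm}

The idea of pushing an inequality for $e^{-\varphi}$ forward by $\nabla\varphi$ was used by Klartag \cite{Kl} and Fathi \cite{Fa} to obtain weighted Poincar\'e inequalities. We apply it to the transport inequality with Bregman cost of Bobkov--Ledoux \cite{BL} and Cordero-Erausquin \cite{Co}. Here $\varphi$ is piecewise linear, so there is no strong convexity to exploit. Two facts take its place. First, short edges force the Bregman cost to dominate a sum of one-coordinate gaps, and each gap is exactly exponential given $S$. This yields (\ref{U}). Second, under an optimal coupling, the event that a coordinate flips meets each line in that coordinate direction in an interval. This controls the flips given {\it either} end of the coupling, and yields (\ref{L}).

In Section 5 we apply Theorem \ref{expo} to the operator that is dual to Marton's weak transport cost \cite{Mar}. For $\nu_1,\nu_2\in\PP(V_x)$, $c>0$ and $f:V_x\to\R\cup\{+\infty\}$ with $f\not\equiv+\infty$, set
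\begin{align}
\T(\nu_1,\nu_2)&=\inf\Big\{\E\sum_j\Prob(X_j\neq Y_j\,|\,X)^2;\ X\sim\nu_1,\ Y\sim\nu_2\Big\},\\
Q_cf(s)&=\min_{p\in\PP(V_x)}\Big\{\int f\,dp+c\sum_jp\{y;\ y_j\neq s_j\}^2\Big\}.\label{Q}
\end{align}
With $H$ denoting relative entropy, we obtain a version of Maurey's property $(\tau)$ \cite{Mau}.

\begin{thm}\label{tau}
Let $x\in P$ and $K=25k/2$. Then $\mu_x$ has mean $x$, and the following hold.
\begin{enumerate}
\item For every $f$ as above, $\int e^{Q_{1/K}f}\,d\mu_x\int e^{-f}\,d\mu_x\leq1$.
\item For all $\nu_1,\nu_2\in\PP(V_x)$, $\T(\nu_1,\nu_2)\leq K\big(H(\nu_1|\mu_x)+H(\nu_2|\mu_x)\big)$.
\item $\mu_x$ satisfies the convex distance inequality with constant $K$.
\end{enumerate}
\end{thm}

Section 6 deals with convex functions, suprema of linear forms and submodular functions. For the last of these, identify sets with their indicator vectors, and recall that the {\it multilinear extension} $F(x)$ is the mean of $f$ under the product measure with marginals $x$.

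\begin{thm}\label{sub}
Let $f:\{0,1\}^n\to[0,\infty)$ be submodular, not necessarily monotone, with marginal values in $[-1,1]$. Let $x\in P$ and assume $m=\int f\,d\mu_x>0$. Then for all $t\geq0$,
\begin{equation}\label{subtails}
\mu_x\{f\geq m+t\}\leq\exp\Big(-\frac{t^2}{4k(m+t)}\Big)\quad\hbox{and}\quad
\mu_x\{f\leq m-t\}\leq\exp\Big(-\frac{t^2}{6km}\Big).
\end{equation}
If $P$ is the base polytope or the independent set polytope of a matroid, then $k\leq2$ and $m\geq F(x)$.
\end{thm}

For matroids, these are of the same form as the bounds known under independent rounding \cite{Vo}. All our results concern the particular rounding $\mu_x$. We do not decide whether swap rounding, maximal entropy rounding or general strongly Rayleigh measures satisfy (\ref{tal}) with an absolute constant.

\section{First examples of Wachspress measures}

\subsection{Polytopes with short edges}

\ex{Example 2.1: The cube}
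Here $k=1$ and $\varphi(w)=\sum_j\big((w_j)_+-x_jw_j\big)$. The measure $\rho$ is a product, and $\mu_x$ is independent rounding.

\ex{Example 2.2: Sampford's sampling design}
Let $V$ consist of all sets of a fixed size, and suppose $0<x_j<1$ for all $j$. Identify $E$ with $\R^n$ modulo constant vectors. On the cone $\{S(w)=B\}$, normalize $w$ by $\min_{i\in B}w_i=0$, and split the integral according to the index that attains this minimum. Each piece is a product of exponential integrals, and we find
\[
\mu_x(B)\ \propto\ \Big(\sum_{i\in B}(1-x_i)\Big)\prod_{i\in B}\frac{x_i}{1-x_i}.
\]
This is Sampford's design \cite{Sa}, which therefore satisfies (\ref{tal}) with $K=25$.

\ex{Example 2.3: Matroids}
Adjacent vertices of the independent set polytope of a matroid differ by $\pm e_i$ or by $e_i-e_j$ \cite[Chapter 40]{Sch}. The base polytope is one of its faces. Thus $k\leq2$ for both.

\ex{Example 2.4: Transitive families}
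If a group of coordinate permutations acts transitively on $V$ and $x$ is the barycenter of $V$, then $\mu_x$ is uniform by symmetry. For instance, a uniformly random basis of $\mathbb{F}_q^r$, seen as a subset of $\mathbb{F}_q^r$, satisfies (\ref{tal}) with $K=25$ for all $q$ and $r$.

\subsection{Long edges are an obstruction}

\begin{prop}\label{lower}
We have $\kappa(P)\geq k/\log3$.
\end{prop}
\pf Let $s,v$ be adjacent vertices that differ in $k$ coordinates, and let $x=\frac12(s+v)$. Since $[s,v]$ is a face, the only unbiased rounding of $x$ is $\frac12(\delta_s+\delta_v)$. For $A=\{s\}$, inequality (\ref{tal}) reads $\frac14(1+e^{k/K})\leq1$. \qed

\medskip
The same point shows that the factor $k/2$ in Theorem \ref{expo} is optimal for every $P$. Take $f(s)=0$, $f(v)=k\lambda$ and $\alpha(s)=0$, and let $\alpha(v)$ be $\lambda$ on the $k$ coordinates where $s$ and $v$ differ and $0$ elsewhere. In both (\ref{U}) and (\ref{L}), the two sides then agree to second order as $\lambda\downarrow0$.

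\ex{Example 2.5: Perfect matchings}
Two perfect matchings of a graph are adjacent exactly when their symmetric difference is a single cycle \cite{Ch}. By Theorem \ref{main}, $\kappa$ is comparable to the length of the longest such cycle. This is consistent with the matching schemes of \cite{CVZ2}, which scale down the marginals in order to obtain concentration.

\begin{rmk}
The measure $\mu_x$ can be sampled approximately by standard methods. By homogeneity, it is also the law of $S(w)$ for $w$ uniform in the polar body $\{\varphi\leq1\}\subset E$, and one linear optimization over $V_x$ decides membership in this body. The body lies between the balls of radii $n^{-1/2}$ and $1/\delta$, where $\delta$ is the distance from $x$ to the relative boundary of its face. Given that face, convex body samplers \cite{GLS,LV} reach total variation error $\eta$ in time polynomial in $n$, $\log(1/\delta)$ and $\log(1/\eta)$. For a matroid, the optimization is the greedy algorithm, the face can be found by submodular minimization, and $\delta\geq1/(N\sqrt n)$ if $Nx$ is integral. We shall not use this remark.
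\end{rmk}

\section{Thresholds and regrets along coordinate lines}

All statements are trivial when $x$ is a vertex, so fix $x\in P$ that is not one and write $\mu=\mu_x$. Coordinates with $x_j\in\{0,1\}$ are constant on $V_x$. We discard them, and assume that $0<x_j<1$ for all $j$. Each coordinate then takes both values on $V_x$. The edges of $\conv V_x$ are edges of $P$, so they change at most $k$ coordinates.

For $u:V_x\to\R$, put
\[
\varphi_u(w)=\max_{v\in V_x}\big\{\ip{w}{v-x}+u(v)\big\},
\]
and let $S^u(w)$ be the maximizer, again unique almost everywhere. Thus $\varphi_0=\varphi$ and $S^0=S$. Define the {\it regret} of a vertex $v$ and the {\it gap} of a coordinate $j$ by
\begin{equation}
D(w,v)=\varphi(w)-\ip{w}{v-x}=\ip{w}{S(w)-v},\qquad g_j(w)=\min_{v:\ v_j\neq S_j(w)}D(w,v).
\end{equation}

\subsection{The law of the gaps}

Fix $j$ and let $\bar e_j$ be the orthogonal projection of $e_j$ on $E$. Then $\ip{\bar e_j}{v-x}=v_j-x_j$ for $v\in V_x$, and so $\bar e_j\neq0$. Write $w=z+t\bar e_j$, with $t\in\R$ and $z\in E_j:=E\cap\bar e_j^{\perp}$. Lebesgue measure on $E$ is a constant multiple of $dz\,dt$.

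\begin{lem}\label{line}
Fix $j$ and $u$. For almost every $z\in E_j$, the following hold.
\begin{enumerate}
\item There is a threshold $\theta^u=\theta^u(z)$ such that $S^u(z+t\bar e_j)$ is a fixed vertex with $j$-th coordinate $0$ for $t<\theta^u$, and a fixed vertex with $j$-th coordinate $1$ for $t>\theta^u$. These two vertices are adjacent.
\item With $\theta=\theta^0$, we have $g_j(z+t\bar e_j)=|t-\theta|$. Under $\rho$, the conditional density of $t$ given $z$ is
\begin{equation}\label{dens}
x_j(1-x_j)\exp\big(-x_j(\theta-t)_+-(1-x_j)(t-\theta)_+\big).
\end{equation}
\end{enumerate}
Consequently $\rho(S_j=1\,|\,z)=x_j$, the measure $\mu$ has mean $x$, and the conditional law of $g_j$ given $S$ is exponential with rate $r_j(S)$.
\end{lem}
\pf For $i=0,1$, let $a_i(z)$ be the maximum of $\ip{z}{v-x}+u(v)$ over the vertices with $v_j=i$. If $v\neq v'$ and $v_j=v_j'$, then $v-v'$ is a non-zero vector of $E_j$. Hence, outside finitely many hyperplanes of $E_j$, each of the two maxima is attained at a single vertex $v^i$. Now
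\[
\varphi_u(z+t\bar e_j)=\max\{a_0-x_jt,\ a_1+(1-x_j)t\},
\]
which gives the first assertion with $\theta^u=a_0-a_1$.

To see that $v^0$ and $v^1$ are adjacent when $u=0$, note that at $t=\theta$ they are the only maximizers of a linear functional over $V_x$. For general $u$, adjacency is to be understood in the subdivision of $\conv V_x$ induced by $u$, where the same argument applies. Only the case $u=0$ of this assertion will be used.

For $u=0$, the two affine functions above differ by $t-\theta$, which gives (2). The density (\ref{dens}) has mass $x_j$ on $(\theta,\infty)$. Given $z$ and $S_j$, the variable $|t-\theta|$ is exponential, with rate $1-x_j$ if $S_j=1$ and rate $x_j$ if $S_j=0$. Since $S$ is a function of $(z,S_j)$ and determines $S_j$, the same law holds given $S$. \qed

\subsection{The regret dominates a sum of gaps}

The next lemma is the only place in Sections 3 and 4 where the length of the edges matters.

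\begin{lem}\label{edge}
For almost every $w$ and every $v\in V_x$,
\begin{equation}
D(w,v)\geq\frac1k\sum_{j:\ v_j\neq S_j(w)}g_j(w).
\end{equation}
\end{lem}
\pf Let $s=S(w)$. The tangent cone of a polytope at a vertex is generated by the edges at that vertex. Hence $v-s=\sum_y\lambda_y(y-s)$, where $y$ ranges over the neighbors of $s$ in $V_x$ and $\lambda_y\geq0$. The $j$-th coordinate of each of the vectors $y-s$ and $v-s$ is either $0$ or $1-2s_j$. There is therefore no cancellation, and
\[
\sum_{y:\ y_j\neq s_j}\lambda_y=\one_{\{v_j\neq s_j\}}\quad\hbox{for every $j$.}
\]
By definition, $D(w,y)\geq g_j(w)\geq0$ for each of the at most $k$ indices $j$ with $y_j\neq s_j$. It follows that
\[
D(w,v)=\sum_y\lambda_yD(w,y)\geq\frac1k\sum_y\lambda_y\sum_{j:\ y_j\neq s_j}g_j(w)=\frac1k\sum_{j:\ v_j\neq s_j}g_j(w).
\]
\qed

\section{Exponential estimates for functions with a certificate}

The proof of Theorem \ref{expo} rests on one inequality, which we use in its dual form for (\ref{U}) and in its primal form for (\ref{L}).

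\subsection{A transport inequality for the regret}

The following is the polyhedral case of the inequality in \cite{BL,Co}, and the passage from (1) to (2) is the duality of Bobkov and G\"otze \cite{BoG}. We include the proof because we shall need the exact form of the coupling.

\begin{prop}\label{PL}
\begin{enumerate}
\item For every $u:V_x\to\R$,
\begin{equation}\label{dual}
\int e^{\varphi-\varphi_u}\,d\rho\leq\exp\Big(-\int u\,d\mu\Big).
\end{equation}
\item Let $\rho'$ be a probability measure on $E$ with bounded density with respect to $\rho$. There exists $u$ such that $S^u$ has law $\mu$ under $\rho'$, and
\begin{equation}\label{primal}
\int D(w,S^u(w))\,d\rho'(w)\leq H(\rho'|\rho).
\end{equation}
\end{enumerate}
\end{prop}
\pf 1) Pr\'ekopa's theorem \cite{Pr} states that marginals of log-concave functions are log-concave. Since $(w,\tau)\mapsto\varphi_{\tau u}(w)$ is convex, the function $\Lambda(\tau)=\log\int e^{\varphi-\varphi_{\tau u}}\,d\rho$ is concave, and $\Lambda(0)=0$. We have $|\varphi_{\tau u}-\varphi|\leq|\tau|\max|u|$, and for almost every $w$ the derivative of $\varphi_{\tau u}(w)$ at $\tau=0$ is $u(S(w))$. Dominated convergence gives $\Lambda'(0)=-\int u\,d\mu$. Inequality (\ref{dual}) is $\Lambda(1)\leq\Lambda'(0)$.

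2) The function $J(u)=\int(\varphi_u-\varphi)\,d\rho'-\int u\,d\mu$ is continuous on $\R^{V_x}$, and is unchanged when a constant is added to $u$. For every $v$ we have $\varphi_u-\varphi\geq u(v)-D(\cdot,v)$, and $D(\cdot,v)$ is $\rho'$-integrable. So for some constant $C$,
\[
J(u)\geq\max u-\int u\,d\mu-C\geq(\max u-\min u)\min_{v\in V_x}\mu(v)-C .
\]
Hence $J$ attains its minimum at some $u$. As in 1), its partial derivative with respect to $u(v)$ exists and equals $\rho'\{S^u=v\}-\mu(v)$. It vanishes at the minimum, so $S^u$ has law $\mu$.

Finally, $D(w,S^u(w))=\varphi(w)-\varphi_u(w)+u(S^u(w))$. The entropy inequality
\begin{equation}\label{ent}
\int G\,d\rho'\leq H(\rho'|\rho)+\log\int e^G\,d\rho,
\end{equation}
applied to the bounded function $G=\varphi-\varphi_u$, together with (\ref{dual}), gives (\ref{primal}). \qed

\subsection{The upper estimate}

\noindent{\bf Proof of (\ref{U}):} Take $u=-f$. By (\ref{cert}) and Lemma \ref{edge},
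\[
\varphi(w)-\varphi_{-f}(w)=\min_{v\in V_x}\{f(v)+D(w,v)\}\geq f(S)-\sum_j\Big(\alpha_j(S)-\frac{g_j(w)}{k}\Big)_+ .
\]
By Lemma \ref{line}, the conditional density of $g_j$ given $S$ is at most $r_j(S)$. Therefore
\[
\E_\rho\Big[\Big(\alpha_j(S)-\frac{g_j}{k}\Big)_+\,\Big|\,S\Big]\leq r_j(S)\int_0^{k\alpha_j(S)}\Big(\alpha_j(S)-\frac gk\Big)\,dg=\frac k2\,r_j(S)\alpha_j(S)^2 .
\]
Jensen's inequality, applied conditionally on $S$, gives
\[
\E_\rho\big[e^{\varphi-\varphi_{-f}}\,\big|\,S\big]\geq\exp\Big(f(S)-\frac k2\,\Gamma(S)\Big).
\]
No independence between the gaps is needed here. Now integrate and use (\ref{dual}). \qed

\subsection{The lower estimate}

Assume that $f$ varies by at most $b$ along edges, and let $\rho'$ be the probability measure proportional to $e^{-f(S(w))}\,d\rho(w)$. Take $u$ from Proposition \ref{PL}(2). Throughout this subsection $w$ has law $\rho'$, and
\[
Y=S(w),\qquad X=S^u(w).
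\]
Thus $X$ has law $\mu$, and
\begin{equation}\label{Hval}
H:=H(\rho'|\rho)=-\E f(Y)-\log\int e^{-f}\,d\mu .
\end{equation}
The gaps are attached to $Y$, whereas the certificate has to be evaluated at $X$. The next lemma passes from one to the other.

\begin{lem}\label{reverse}
Let $p_j=\Prob(X_j\neq Y_j\,|\,X)$. Then for every $j$,
\begin{equation}
\E\Big[\frac{p_j^2}{r_j(X)}\Big]\leq2e^b\,\E\big[g_j\one_{\{X_j\neq Y_j\}}\big].
\end{equation}
\end{lem}
\pf Write $w=z+t\bar e_j$ and set $q=\Prob(X_j\neq Y_j\,|\,z,X_j)$. We claim that
\begin{equation}\label{claim}
\frac{q^2}{r_j(X)}\leq2e^b\,\E\big[g_j\one_{\{X_j\neq Y_j\}}\,\big|\,z,X_j\big].
\end{equation}
By Lemma \ref{line}, $Y_j=\one_{\{t>\theta\}}$ and $X_j=\one_{\{t>\theta^u\}}$. So $X_j\neq Y_j$ exactly when $t$ lies between the two thresholds. Let $\Delta=|\theta-\theta^u|$ and $r=r_j(X)$. We may assume $q>0$, so that either $X_j=1$ and $\theta^u<\theta$, or $X_j=0$ and $\theta^u>\theta$.

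In both cases the conditioning confines $t$ to a half-line containing $\theta$. The point $\theta$ cuts it into an interval of length $\Delta$, on which $X_j\neq Y_j$, and a half-line, on which $X_j=Y_j$. Parametrize each piece by $g=|t-\theta|=g_j$. By (\ref{dens}), the conditional density is proportional to
\[
e^{-(1-r)g}\ \hbox{ on the interval,}\qquad \gamma\,e^{-rg}\ \hbox{ on the half-line.}
\]
Here $\gamma$ is the ratio of the values of $e^{-f(Y)}$ on the two pieces. The two values of $Y$ are adjacent vertices of $P$, so $\gamma\geq e^{-b}$.

Let $M=\int_0^\Delta e^{-(1-r)g}\,dg$. Then
\[
q=\frac{M}{M+\gamma/r}\leq e^b\,r\,M .
\]
A function on $[0,\infty)$ with values in $[0,1]$ and integral $M$ has first moment at least $M^2/2$. Hence
\[
\E\big[g_j\one_{\{X_j\neq Y_j\}}\,\big|\,z,X_j\big]=\frac qM\int_0^\Delta g\,e^{-(1-r)g}\,dg\geq\frac{qM}{2}\geq\frac{q^2}{2e^b\,r},
\]
which is (\ref{claim}). By Lemma \ref{line}(1), $X$ is a function of $(z,X_j)$. Thus $p_j=\E[q\,|\,X]$ and $p_j^2\leq\E[q^2\,|\,X]$. Taking expectations in (\ref{claim}) completes the proof. \qed

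\medskip
\noindent{\bf Proof of (\ref{L}):} Lemma \ref{reverse}, Lemma \ref{edge} and (\ref{primal}) give
\[
\E\sum_j\frac{p_j^2}{r_j(X)}\leq2ke^b\,\E D(w,X)\leq2ke^bH .
\]
By (\ref{cert}) and the inequality between the arithmetic and geometric means,
\[
\E f(X)-\E f(Y)\leq\E\sum_j\alpha_j(X)p_j\leq\E\sum_j\Big(\frac{ke^b}{2}\,r_j(X)\alpha_j(X)^2+\frac{p_j^2}{2ke^b\,r_j(X)}\Big)\leq\frac k2\,e^b\int\Gamma\,d\mu+H .
\]
Since $\E f(X)=\int f\,d\mu$, substituting (\ref{Hval}) yields (\ref{L}). \qed

\section{Inequalities of Maurey, Marton and Talagrand}

\subsection{Certificates for the operator $Q_c$}

Every function in the range of $Q_c$ satisfies the hypotheses of Theorem \ref{expo}, however irregular $f$ may be.

\begin{lem}\label{Qlem}
Let $h=Q_cf$. For each $s\in V_x$, choose a minimizer $p_s$ in (\ref{Q}) and put $m_j(s)=p_s\{y;\ y_j\neq s_j\}$. Then $h$ is finite, $h\leq f$, and:
\begin{enumerate}
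\item $\alpha=2cm$ is a certificate for $h$, so that $\Gamma\leq4c^2|m|^2$;
\item $|h(s)-h(v)|\leq ck$ whenever $s$ and $v$ are adjacent;
\item $Q_{c'}f\leq h-(c-c')|m|^2$ for $0<c'\leq c$.
\end{enumerate}
\end{lem}
\pf The choice $p=\delta_s$ shows $h\leq f$, and using $p_s$ in the definition of $Q_{c'}f(s)$ gives (3). For $p\in\PP(V_x)$, write $m^s_j(p)=p\{y;\ y_j\neq s_j\}$. These numbers lie in $[0,1]$, and $m_j^s(p)=m_j^v(p)$ when $s_j=v_j$. This gives (2).

For (1), the first order condition at $p_s$ says that for every $p$ with $\int f\,dp<\infty$,
\[
\int f\,dp+\ip{\alpha(s)}{m^s(p)}\geq\int f\,dp_s+\ip{\alpha(s)}{m(s)}=h(s)+c|m(s)|^2 .
\]
Apply this to $p=p_v$. Since $c|m(v)|^2\geq\ip{\alpha(s)}{m(v)}-c|m(s)|^2$, we obtain
\begin{align*}
h(v)&\geq\int f\,dp_v+\ip{\alpha(s)}{m^v(p_v)}-c|m(s)|^2\\
&\geq\int f\,dp_v+\ip{\alpha(s)}{m^s(p_v)}-c|m(s)|^2-\sum_{j:\,v_j\neq s_j}\alpha_j(s)\ \geq\ h(s)-\sum_{j:\,v_j\neq s_j}\alpha_j(s).
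\end{align*}
\qed

\subsection{Proof of Theorems \ref{tau} and \ref{main}}

The mean of $\mu$ was computed in Lemma \ref{line}. Set
\[
c_0=\frac1{5k},\qquad c_1=\frac1{10k},\qquad c_2=\frac{2}{25k}=\frac1K .
\]
Since $e^{1/5}\leq\frac54$, we have $2kc_0^2e^{kc_0}\leq c_0-c_1$. Also $2kc_1^2=c_1-c_2$.

1) Let $h_0=Q_{c_0}f$, with the certificate from Lemma \ref{Qlem} and with $b=kc_0$. That lemma gives $Q_{c_1}f\leq h_0-\frac k2e^b\,\Gamma$. By (\ref{L}) and $h_0\leq f$,
\begin{equation}\label{half}
\int Q_{c_1}f\,d\mu\leq-\log\int e^{-h_0}\,d\mu\leq-\log\int e^{-f}\,d\mu .
\end{equation}
Next let $h_1=Q_{c_1}f$, with its own certificate. Now $Q_{c_2}f\leq h_1-\frac k2\Gamma$, so (\ref{U}) and (\ref{half}) give
\[
\int e^{Q_{c_2}f}\,d\mu\leq\exp\Big(\int h_1\,d\mu\Big)\leq\Big(\int e^{-f}\,d\mu\Big)^{-1}.
\]

2) We use Kantorovich duality for weak transport costs, due to Gozlan, Roberto, Samson and Tetali \cite{GRST}; see also Bowles and Ghoussoub \cite[Section 3]{BG}. For the present cost on a finite space, it reads
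\[
c\,\T(\nu_1,\nu_2)=\sup\Big\{\int Q_cf\,d\nu_1-\int f\,d\nu_2;\ f:V_x\to\R\Big\}.
\]
Take $c=1/K$. By the entropy inequality (\ref{ent}), the expression in braces is at most
\[
H(\nu_1|\mu)+H(\nu_2|\mu)+\log\int e^{Q_cf}\,d\mu+\log\int e^{-f}\,d\mu ,
\]
and the last two terms have non-positive sum by 1).

3) Replacing $A$ by $A\cap V_x$ preserves $\mu(A)$ and can only increase $d(\cdot,A)$. So we may assume that $\emptyset\neq A\subset V_x$. Apply 1) to the function that is $0$ on $A$ and $+\infty$ elsewhere, for which $Q_cf=c\,d(\cdot,A)^2$.

This proves Theorem \ref{tau}. Together with Proposition \ref{lower} and Example 2.3, it proves Theorem \ref{main}. \qed

\section{Convex and submodular functions of the rounded point}

\subsection{Convex functions and suprema of linear forms}

\begin{cor}
Let $f:\R^n\to\R$ be convex and $L$-Lipschitz for the Euclidean norm, and let $m=\int f\,d\mu_x$. Then for $t\geq0$,
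\[
\mu_x\{f\geq m+t\}\leq e^{-t^2/(2kL^2)}\quad\hbox{and}\quad\mu_x\{f\leq m-t\}\leq e^{-t^2/(10kL^2)} .
\]
\end{cor}
\pf The absolute values of the coordinates of a subgradient form a certificate with $\Gamma\leq L^2$. By (\ref{U}), $\int e^{\lambda(f-m)}\,d\mu\leq e^{k\lambda^2L^2/2}$ for $\lambda\geq0$, which gives the first bound.

For the second, let $A=\{s\in V_x;\ f(s)\leq m-t\}$, which we may assume is non-empty. By convexity $f\leq m-t+L\,d(\cdot,A)$, so $t\leq L\int d(\cdot,A)\,d\mu$. Inequality (\ref{half}), for the function that is $0$ on $A$ and $+\infty$ elsewhere, gives $\int d(\cdot,A)^2\,d\mu\leq10k\log(1/\mu(A))$. \qed

\medskip
Keeping the weights $r_j$ gives a Bernstein-type bound, in the spirit of Talagrand's inequality for empirical processes \cite{Ta2}. It is useful when many marginals are close to $0$ or $1$, since $\int r_j\,d\mu_x=2x_j(1-x_j)$.

\begin{cor}
For a finite non-empty set $\mathcal A\subset[-1,1]^n$, let
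\[
Z(s)=\max_{a\in\mathcal A}\ip{a}{s-x},\qquad W(s)=\max_{a\in\mathcal A}\sum_ja_j^2r_j(s),\qquad\sigma^2=\int W\,d\mu_x .
\]
Then for $t>0$,
\[
\mu_x\Big\{\Big|Z-\int Z\,d\mu_x\Big|\geq t\Big\}\leq2\exp\Big(-\min\Big\{\frac{t^2}{8k\sigma^2},\frac t{4k}\Big\}\Big).
\]
\end{cor}
\pf With $a$ a maximizer at $s$ in each case, $Z$ has the certificate $(|a_j|)_j$ and $W$ has the certificate $(a_j^2r_j(s))_j$. For both, $\Gamma\leq W$. By (\ref{U}), $\int e^{\beta W/2}\,d\mu\leq e^{\beta\sigma^2}$ for $0\leq\beta\leq1/k$.

Let $\bar Z=Z-\int Z\,d\mu$ and $0\leq\lambda\leq1/(2k)$. By Cauchy--Schwarz, then (\ref{U}) for $2\lambda\bar Z$ and the last bound with $\beta=4k\lambda^2$,
\[
\int e^{\lambda\bar Z}\,d\mu\leq\Big(\int e^{2\lambda\bar Z-2k\lambda^2W}\,d\mu\Big)^{1/2}\Big(\int e^{2k\lambda^2W}\,d\mu\Big)^{1/2}\leq e^{2k\lambda^2\sigma^2}.
\]
Inequality (\ref{L}) with $b=k\lambda\leq\frac12$ gives the same bound for $\int e^{-\lambda\bar Z}\,d\mu$. Apply Markov's inequality with $\lambda=\min\{t/(4k\sigma^2),1/(2k)\}$. \qed

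\subsection{Submodular functions}

A non-monotone function needs a certificate that charges absent elements as well as present ones. We build it from Shapley's marginal vectors \cite{Sh}.

\begin{lem}\label{subcert}
A function $f$ as in Theorem \ref{sub} has a certificate with $\Gamma\leq2f$.
\end{lem}
\pf Fix a set $B$ and put $\psi(I)=f(B)-f(B\triangle I)$. For any set $C$, submodularity gives $f(B)+f(C)\geq f(B\cap C)+f(B\cup C)$, that is,
\begin{equation}\label{split}
f(B)-f(C)\leq\psi(B\setminus C)+\psi(C\setminus B).
\end{equation}
Let $G$ be either $B$ or its complement. On the subsets of $G$, the function $\psi$ is supermodular, vanishes at $\emptyset$, is at most $f(B)$, and has increments at most $1$. The function $\bar\psi(I)=\max_{I'\subset I}\psi(I')$ has the same four properties, and is non-decreasing.

Enumerate $G=\{j_1,j_2,\dots\}$ and set
\[
\alpha_{j_i}(B)=\bar\psi(\{j_1,\dots,j_i\})-\bar\psi(\{j_1,\dots,j_{i-1}\})\in[0,1].
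\]
By supermodularity, $\sum_{j\in I}\alpha_j(B)\geq\bar\psi(I)\geq\psi(I)$ for all $I\subset G$. Also $\sum_{j\in G}\alpha_j(B)=\bar\psi(G)\leq f(B)$. Doing this for both choices of $G$ gives a certificate by (\ref{split}), and $\Gamma(B)\leq\sum_j\alpha_j(B)\leq2f(B)$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{sub}:} By Lemma \ref{subcert} and (\ref{U}), $\int e^{(\lambda-k\lambda^2)f}\,d\mu\leq e^{\lambda m}$ for $\lambda\geq0$. For $\lambda\leq1/k$, Markov's inequality gives
\[
\mu\{f\geq m+t\}\leq\exp\big(-\lambda t+k\lambda^2(m+t)\big).
\]
The choice $\lambda=t/(2k(m+t))$ yields the first bound in (\ref{subtails}).

For the second we may assume $t\leq m$. By (\ref{L}) with $b=k\lambda$,
\[
\mu\{f\leq m-t\}\leq\exp\big(-\lambda t+k\lambda^2e^{k\lambda}m\big).
\]
Take $\lambda=t/(3km)$ and use $e^{1/3}\leq\frac32$.

It remains to show that $m\geq F(x)$ for matroids. As in \cite{QS}, we make the coordinates independent one at a time. Let $\partial_jf$ be the marginal value of coordinate $j$, and let $A_jf(s)=f(s)-(s_j-x_j)\partial_jf(s)$. This is the average of $f$ over coordinate $j$, and it is again submodular.

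Fix $z\in E_j$, and let $v^0,v^1$ be the two values of $S$ on the corresponding line. They are adjacent, so $v^1-v^0$ is $e_j$ or $e_j-e_i$ for some $i$. In both cases $\partial_jf(v^1)\geq\partial_jf(v^0)$. By Lemma \ref{line},
\[
\E_\rho[f(S)-A_jf(S)\,|\,z]=x_j(1-x_j)\big(\partial_jf(v^1)-\partial_jf(v^0)\big)\geq0 .
\]
Thus $\int f\,d\mu\geq\int A_jf\,d\mu$ for every submodular $f$ and every $j$. Iterating gives $m\geq\int A_n\cdots A_1f\,d\mu=F(x)$. \qed

\end{document}
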